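\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\IR}{IR}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\XX}{\mathbb X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
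\newcommand{\sF}{\mathsf F}
\newcommand{\sH}{\mathsf H}
\newcommand{\sV}{\mathsf V}
\newcommand{\bw}{\mathbf w}
\newcommand{\bz}{\mathbf z}
\newcommand{\bn}{\boxtimes n}

\title[Euclidean orbit closures and iterated residues]{Grothendieck classes of Euclidean quiver orbit closures as iterated residues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Allman expressed the Grothendieck class of an orbit closure of a Dynkin quiver as an iterated residue, assuming rational singularities. We give a residue formula for every orbit closure of every acyclic quiver of Dynkin or Euclidean type, with no hypothesis on the singularities. Euclidean orbit closures need not be normal or Cohen--Macaulay, and the formula has explicit correction terms that account for this. The proof also shows that these orbit closures are Du Bois.
\end{abstract}

\maketitle

\section*{Introduction}

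Let $Q$ be a connected quiver without oriented cycles, with vertex set $Q_0$ and arrows $a\colon t(a)\to h(a)$. A dimension vector $v$ determines spaces $E_i=\C^{v_i}$, the representation space $V=\bigoplus_a\Hom(E_{t(a)},E_{h(a)})$, and the group $G=\prod_iGL(E_i)$. We regard points of $V$ as modules over the path algebra and write $\Omega_M$ for the closure of the orbit of $M$. This paper computes
\[[\cO_{\Omega_M}]\in K_G(V)\]
for every $M$, whenever $Q$ is of Dynkin or Euclidean (extended Dynkin) type.

For Dynkin quivers, Buch \cite{Buc08} gave a formula for this class in terms of stable Grothendieck polynomials. Allman \cite{All14} gave an iterated residue formula, lifting the cohomological one of Rim\'anyi \cite{Rim14}. Both $K$-theoretic formulas push forward the structure sheaf of Reineke's resolution \cite{Rei03}, so both assume that $\Omega_M$ has rational singularities. This assumption was verified in types $A$ and $D$ by Bobi\'nski and Zwara \cite{BZ01,BZ02}, and for one-step orbit closures by L\H{o}rincz and Weyman \cite{LW19}. The latter also resolve the normalizations of a class of one-step orbit closures of Euclidean type. Outside Dynkin type the assumption fails. Zwara \cite{Zwa03} found a Kronecker orbit closure that is neither unibranch nor Cohen--Macaulay, and Chindris \cite{Chi11} extended the example to every non-Dynkin $Q$.

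Let $Q$ be Euclidean with null root $\delta$, and let $M=P\oplus R\oplus I$ be the decomposition into preprojective, regular and preinjective parts. Our main result, Theorem \ref{thm:main}, reads
\[
[\cO_{\Omega_M}]=\IR(P,R,I)-\sum_{a,b\ge1}(-1)^{a+b}\IR(P_b,R,\boldsymbol\xi_{a+b},I_a).
\]
Each term of this finite sum is one iterated residue, namely Allman's with an explicit Laurent polynomial inserted in the numerator. The first term is the class of a resolution. In the others, $b\delta$ is removed from $P$ and $a\delta$ from $I$, and the two are collected in a new block $\boldsymbol\xi_{a+b}$. We also remove the hypothesis from Allman's theorem and extend it to preprojective and preinjective modules of any acyclic quiver.

The proof describes the degree $n$ part of a coordinate ring by a complex on the $n$th symmetric power of a weighted projective line. One description shows that this complex has no cohomology in positive degrees. Another shows that it has none in negative degrees, and gives its Euler characteristic.

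Several tools are borrowed. Resolutions by Grassmannians of functors come from \cite{Zwa02,CFR13}, and we use Bott's theorem in Kapranov's range \cite{Kap88}. For Quot schemes of $\PP^1$, vanishing theorems like Proposition \ref{prop:tower} are due to Lin \cite{Lin25} and Gautam, Lin and Sinha \cite{GLS25}. Proposition \ref{prop:local} uses a quotient construction in the style of \cite{KP79}, and at ordinary points it is close to Howe duality for current groups \cite{FKM23}.

Section \ref{s:reps} collects facts about modules and sheaves. Sections \ref{s:res} and \ref{s:IR} describe the resolutions and residues. Section \ref{s:main} states the main theorem and applies it to Zwara's example. Sections \ref{s:push} and \ref{s:glue} contain the push-forward and gluing results, and Section \ref{s:proof} proves the theorem. Section \ref{s:cons} gives consequences. We work over $\C$.

\section{Quiver representations and sheaves}\label{s:reps}

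\subsection{Euclidean quivers}
Write $\langle u,w\rangle=\sum_iu_iw_i-\sum_au_{t(a)}w_{h(a)}$ for the Euler form and $\varepsilon_i$ for the unit vectors. An object $F$ is \emph{rigid} if $\Ext^1(F,F)=0$.

If $Q$ is Euclidean, then $\langle u,u\rangle\ge0$, with equality exactly on $\mathbb Z\delta$. The regular modules form an abelian category, a product of categories of nilpotent representations of cyclic quivers. Radicals and simplicity of regular modules always refer to this category. Let $H_m$ denote a general module of dimension $m\delta$.

Let $P$ be preprojective and $I$ preinjective. Call $b\ge0$ \emph{admissible} for $P$ if a general map $P\to H_b$ is surjective, and let $P_b$ be its kernel. Call $a\ge0$ \emph{admissible} for $I$ if a general map $H_a\to I$ is injective, and let $I_a$ be its cokernel. These modules are well defined up to isomorphism, since there are finitely many preprojective or preinjective modules of each dimension.

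\subsection{Weighted projective lines}
For Euclidean $Q$ there is a smooth proper orbifold curve $\XX$, with coarse space $\PP^1$, whose derived category is that of $Q$ \cite{GL87}. The indecomposable projectives $T_i$ are vector bundles; put $T=\bigoplus T_i$. Under this equivalence:
\begin{itemize}
\item regular modules are torsion sheaves, and $H_m$ is the structure sheaf of $m$ general points;
\item preprojective modules are the bundles $N$ with $\Ext^1(T,N)=0$;
\item preinjective modules are the shifts $N[1]$ of bundles with $\Hom(T,N)=0$.
\end{itemize}
The rank of a sheaf of class $u$ is $\langle u,\delta\rangle$. Bundles whose classes differ by a multiple of $\delta$ are locally isomorphic.

Let $\cO(1)$ be pulled back from $\PP^1$. On replacing $T$ by $T(-k)$ for large $k$, any bounded family of sheaves becomes a family of modules without preinjective summands. We refer to this as \emph{twisting}. It shows that the stack $\cM_e$ of sheaves of class $e$ is smooth and irreducible. The closure of a point $N$ of this stack is denoted by $\overline N$.

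For any bundle $P\ne0$ and any $b$, we define $P_b$ as the sheaf kernel of a general map $P\to H_b$. When $P$ is a module, $P_b$ is a module exactly when $b$ is admissible, and the two definitions then agree. Dually, put $I'=(I[-1])^*$. Then $(I'_a)^*[1]$ is a module exactly when $a$ is admissible, and in that case it is $I_a$.

We use three standard facts.
\begin{enumerate}
\item[(A)] For modules or for sheaves, the stack of filtered objects is an iterated vector bundle stack over the product of the stacks of subquotients, because $\Ext^2=0$. So if $F$ is rigid, the scheme of flags in $F$ with given classes is smooth over that product, with irreducible or empty fibers.
\item[(B)] If $Q$ is Euclidean, $\dim N=\dim M$, and $\dim\Hom(N,X)\ge\dim\Hom(M,X)$ for all modules $X$, then $N\in\Omega_M$ \cite{Bon95}.
\item[(C)] Orbit closures of nilpotent representations of cyclic quivers are open subsets of affine Schubert varieties \cite[\S11]{Lus90}, \cite{Mag02}. Hence they have rational singularities \cite{Kum02}.
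\end{enumerate}

\subsection{Presentations}\label{ss:pres}
Put $F_0=\bigoplus_iT_i\otimes E_i$, $F_1=\bigoplus_aT_{h(a)}\otimes E_{t(a)}$, and $W=\Hom(F_1,F_0)$. Let $W^\circ\subset W$ consist of the maps that are injective as module maps. By (A), taking cokernels is a smooth map $W^\circ\to[V/G]$. The standard projective resolution is an equivariant map $V\to W^\circ$ lifting $V\to[V/G]$. So identities in $K_G(V)$ can be checked on $W^\circ$.

\section{Resolution of singularities}\label{s:res}

Let $e^1+\dots+e^k=v$. Consider the variety of modules $N\in V$ with a flag of submodules $N=N^0\supset\dots\supset N^k=0$ such that $\dim N^{l-1}/N^l=e^l$. It is a vector bundle over a product of flag varieties, and its map $\rho$ to $V$ is proper. For equivariant $K$-classes $\theta_l$ on the representation spaces of dimension $e^l$, put
\[\theta_1\star\dots\star\theta_k=\rho_*\prod_l\theta_l(N^{l-1}/N^l).\]
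This is the usual associative Hall product.

For an irreducible $G$-variety $Y$ proper over $V$, let $\{Y\}\in K_G(V)$ be the push-forward of the structure sheaf of an equivariant resolution of $Y$. It is a birational invariant, and any model with rational singularities computes it. By (A), $\{Y_1\}\star\dots\star\{Y_k\}$ is the corresponding class of the variety of flags with a point of $Y_l$ over the $l$th subquotient.

We define the \emph{layers} $U_1,\dots,U_k$ of $M$ in two cases.
\begin{itemize}
\item If $M$ is preprojective or preinjective, they are its isotypic components, ordered so that $\Hom(U_l,U_j)=\Ext^1(U_j,U_l)=0$ for $j<l$. They are rigid, so $\{\Omega_{U_l}\}=1$.
\item If $Q$ is Euclidean and $M$ is regular, then $U_l=\rad^{l-1}M/\rad^lM$.
\end{itemize}

\begin{lem}\label{lem:layers}
In both cases $\{\Omega_M\}=\{\Omega_{U_1}\}\star\dots\star\{\Omega_{U_k}\}$.
\end{lem}

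\begin{proof}
The flags with subquotients $U_l$ form an irreducible variety. In the first case, as in \cite{Rei03}, each such flag splits and is the only one in its module. In the second, being the radical filtration is a nonempty open condition, and the radical layers determine a regular module. So this variety maps birationally to $\Omega_M$.
\end{proof}

\section{Iterated residue operations}\label{s:IR}

As in \cite{All14}, where the operation is attributed to Rim\'anyi and Szenes, $\Res_{z=0,\infty}$ is the sum of the residues at $0$ and $\infty$. For an ordered alphabet $\bz$ we iterate it, and put $\Delta(\bz)=\prod_{i<j}(1-z_j/z_i)$. Consider the Grassmann bundle of rank $r$ quotients of a bundle with Grothendieck roots $\mathbb A$. A symmetric Laurent polynomial $f$ in the roots of the quotient pushes forward to
\begin{equation}\label{eq:gysin}
\Res_{\bz=0,\infty}\Big(f(\bz^{-1})\,\Delta(\bz)\prod_{y\in\bz}\frac{dy/y}{\prod_{x\in\mathbb A}(1-xy)}\Big),\qquad|\bz|=r;
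\end{equation}
see \cite[Section 5]{All14}.

A \emph{block} is a pair $(e,\theta)$, where $\theta$ is an equivariant $K$-class on the representation space of dimension $e$. Given blocks $(e^1,\theta_1),\dots,(e^k,\theta_k)$, list the pairs $(l,i)$ with $i\in Q_0$ by increasing $l$, and for fixed $l$ with tails before heads. If the $s$th pair is $(l,i)$, set $i_s=i$ and take an alphabet $\bz_s$ of $e^l_i$ variables. Let $p$ be the number of pairs and $\mathbb E_j$ the set of Grothendieck roots of $E_j$. Put
\[
\Lambda_{j,s}(y)=\frac{\prod_{x\in\mathbb E_j}(1-xy)}{\prod_{r<s,\ i_r=j}\ \prod_{x\in\bz_r}(1-y/x)}.
\]
The iterated residue of the list of blocks is
\begin{equation}\label{eq:IR}
\IR=\Res_{\bz_1=0,\infty}\cdots\Res_{\bz_p=0,\infty}
\left(\prod_{l=1}^k\theta_l\cdot\prod_{s=1}^p\Delta(\bz_s)\prod_{y\in\bz_s}
\frac{\prod_{h(a)=i_s}\Lambda_{t(a),s}(y)}{\Lambda_{i_s,s}(y)}\,\frac{dy}y\right).
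\end{equation}
Here $\theta_l$ is evaluated on the inverses of the variables of the $l$th block. When all $\theta_l=1$, the integrand is Allman's $\prod_sR_sI_sD_s$, with arrows counted with multiplicity.

\begin{lem}\label{lem:IR}
The residue \eqref{eq:IR} equals $\theta_1\star\dots\star\theta_k$.
\end{lem}

\begin{proof}
This is Allman's computation. Since tails precede heads, a flag of submodules has a unique refinement that removes one vertex at a time in the listed order. Step $s$ chooses a quotient of the current space at $i_s$ that kills the incoming arrows. This is the zero locus of a regular section on a Grassmann bundle. The current space at $j$ is $E_j$ minus the earlier quotients at $j$, so the product of $1-xy$ over its roots $x$ is $\Lambda_{j,s}(y)$. Apply \eqref{eq:gysin} to the Koszul classes for $s=p,\dots,1$.
\end{proof}

For Euclidean $Q$ we need two kinds of insertion. If $U=\bigoplus_jS_j^{r_j}$ with the $S_j$ distinct simple regular modules, define a class in the dimension vector of $U$ by
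\[
\Theta_U=\prod_j\Res_{\bw_j=0,\infty}\Big(\Delta(\bw_j)\prod_{y\in\bw_j}\frac{dy}y\prod_{i\in Q_0}\prod_{x\in\mathbb E_i}(1-xy)^{-\langle\varepsilon_i,\dim S_j\rangle}\Big),\qquad|\bw_j|=r_j.
\]
In dimension $m\delta$ with $m\ge1$, define a character and a block by
\[\xi=\prod_i(\det E_i)^{-\langle\varepsilon_i,\delta\rangle},\qquad\boldsymbol\xi_m=(m\delta,\xi^{m-1}).\]

\section{The main theorem}\label{s:main}

Inside the symbol $\IR$, a preprojective or preinjective module stands for the list of blocks $(\dim U_l,1)$ given by its layers. A regular module stands for the list $(\dim U_l,\Theta_{U_l})$. Commas denote concatenation.

\begin{thm}\label{thm:main}
Let $Q$ be a connected quiver without oriented cycles.
\begin{enumerate}
\item[(a)] If $M$ is preprojective or preinjective, in particular if $Q$ is Dynkin and $M$ is arbitrary, then $[\cO_{\Omega_M}]=\IR(M)$.
\item[(b)] If $Q$ is Euclidean and $M=P\oplus R\oplus I$ is arbitrary, then
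\begin{equation}\label{eq:main}
[\cO_{\Omega_M}]=\IR(P,R,I)-\sum_{a,b\ge1}(-1)^{a+b}\IR(P_b,R,\boldsymbol\xi_{a+b},I_a),
\end{equation}
where $a$ is admissible for $I$ and $b$ is admissible for $P$.
\end{enumerate}
\end{thm}

\begin{example}
Take the Kronecker quiver $1\rightrightarrows2$ and $M=P\oplus I$, with indecomposable summands of dimensions $(1,2)$ and $(2,1)$. This is Zwara's example. Only $a=b=1$ occurs, and $P_1$ and $I_1$ are simple. Specialize the roots of $E_1$ to $q$ and those of $E_2$ to $1$. Both terms are push-forwards from vector bundles over $\PP^2\times\PP^2$, and one finds
\begin{align*}
\IR(P,I)&=1+9q^2-38q^3+36q^4+q^6-18q^7+9q^8,\\
\IR(P_1,\boldsymbol\xi_2,I_1)&=q^2(1-q)^6(9+20q+21q^2+6q^3+q^4).
\end{align*}
The first line is what Allman's formula would give. Because of the term $+9q^2$, it is not the class of any subscheme of $V$. The theorem gives the difference,
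\[[\cO_{\Omega_M}]=1-4q^3-14q^6+72q^7-90q^8+36q^9-q^{12}.\]
The term $-4q^3$ records the four coefficients of the determinant of the pencil.
\end{example}

\section{Vanishing and push-forward}\label{s:push}

\begin{prop}\label{prop:tower}
Let $Q$ be acyclic, $F$ a rigid module, and $S\subset F$ a preprojective submodule. Let $Z$ be the closure, in the quiver Grassmannian of $F$, of the set of submodules isomorphic to $S$. Let $\cQ$ be the universal quotient. Then $Z$ has rational singularities. For projective modules $X_1,\dots,X_n$, the bundle $\bigotimes_j\Hom(X_j,\cQ)$ on $Z$ has no higher cohomology, and $\bigotimes_j\Hom(X_j,F)$ surjects onto its sections.
\end{prop}

\begin{proof}
We use contravariant functors on the category of preprojective modules. Let $\tilde Z$ be the projective scheme of subfunctors $\sF\subset\sH=\Hom(-,F)$ with $\dim\sF(X)=\dim\Hom(X,S)$ for all $X$, and put $\sV=\sH/\sF$.

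For indecomposable $X$, let $X\to X^+$ be minimal left almost split, with cokernel $\tau^{-1}X$ (zero if $X$ is injective). For every module $N$ the sequence
\[0\to\Hom(\tau^{-1}X,N)\to\Hom(X^+,N)\to\Hom(X,N)\to\C^{m_X(N)}\to0\]
is exact, where $m_X(N)$ is the multiplicity of $X$ in $N$. Choose a complement $C_X$ to the image of $\sH(X^+)$ in $\sH(X)$. The preprojective component is the mesh category of its Auslander--Reiten quiver. So giving $\sV$ amounts to choosing, successively against the arrows of that quiver, a quotient $\sV(X)$ of
\[\mathcal E_X=\sV(X^+)\oplus C_X\]
that kills the image of $\sV(\tau^{-1}X)$. There is a choice only at the finitely many predecessors of summands of $S$. Thus $\tilde Z$ is the zero scheme of a section of $\bigoplus_X\Hom(\sV(\tau^{-1}X),\sV(X))$ on a tower of Grassmann bundles. The exact sequence gives
\begin{equation}\label{eq:window}
\rk\mathcal E_X-\rk\sV(X)-\rk\sV(\tau^{-1}X)=m_X(S)\ge0,
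\end{equation}
so the expected dimension is $\rk\sV(S)$.

A projective cover of $\sF$ comes from a map $Y_0\to F$. Let $Y_1$ be its kernel and $U$ its image. Then $\Hom(-,Y_1)\to\Hom(-,Y_0)$ is a projective resolution of $\sF$, and comparing dimensions gives $Y_0\cong S\oplus Y_1$. Since $F$ is rigid, $\Ext^1(\sF,\sH)\subset\Ext^1(U,F)=0$. Hence $\Ext^1(\sF,\sV)=0$, and the tangent space $\Hom(\sF,\sV)$ has dimension $\rk\sV(S)$. So $\tilde Z$ is smooth and the section is regular.

Put $\tilde\sH(X)=\tilde\sH(X^+)\oplus C_X$ for $X$ in the tower, and $\tilde\sH(X)=\sH(X)$ otherwise. At each stage, tensor the Koszul complexes introduced so far with any product $\bigotimes_j\sV(X_j)$ of the bundles defined so far. We claim that the result has no hypercohomology in positive degrees, and that $\bigotimes_j\tilde\sH(X_j)$ surjects onto degree zero.

Let $X$ be the last stage. By \eqref{eq:window}, each Schur functor $\mathbb S_\lambda\sV(X)$ occurring in
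\[\sV(X)^{\otimes k}\otimes\textstyle\bigwedge^j\big(\sV(\tau^{-1}X)\otimes\sV(X)^*\big)\]
has all $\lambda_i\ge\rk\sV(X)-\rk\mathcal E_X$. In this range Bott's theorem says that its derived direct image is $\mathbb S_\lambda\mathcal E_X$ if $\lambda$ is a partition, and zero otherwise. So $\sV(X)^{\otimes k}$ times the last Koszul complex pushes forward to a complex in degrees $\le0$. Its terms are summands of sums of products of earlier bundles, and its degree zero term is a split quotient of $\mathcal E_X^{\otimes k}$. The claim follows by induction. On $\tilde Z$ the maps $\tilde\sH\to\sV$ factor through $\sH$, so the cohomological assertions hold on $\tilde Z$.

The case $n=0$ shows that $\tilde Z$ is connected. The subfunctors isomorphic to $\Hom(-,S)$ fill a subset of full dimension, and evaluation on projectives maps this subset injectively to $Z$. So $\tilde Z\to Z$ is a resolution. Powers of the ample bundle $\bigotimes_i\det\Hom(T_i,\cQ)$ are summands of the products above. Hence they have no higher cohomology on $\tilde Z$, and their sections come from $Z$. It follows that the derived direct image of $\cO_{\tilde Z}$ is $\cO_Z$.
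\end{proof}

\begin{cor}\label{cor:rat}
Orbit closures of preprojective or preinjective modules have rational singularities. So does $\overline N$ for every bundle $N$ on $\XX$.
\end{cor}

\begin{proof}
For a large injective $F$, the quiver Grassmannian maps smoothly onto $[V/G]$. The other cases follow by duality and by twisting.
\end{proof}

From now on $Q$ is Euclidean.

\begin{prop}\label{prop:hom}
Let $B$ be a variety smooth over $\cM_e\times\cM_{e+m\delta}\times\mathcal N$, where $m\ge0$ and $\mathcal N$ has rational singularities. Let $\cA,\cB$ be the two families of sheaves, and let $L\to B$ be the scheme of maps $\cA\to\cB$.

If $\RHom(\cA,\cB)$ is represented by a map of bundles $\mathcal W^0\to\mathcal W^1$, then $L$ is cut out of $\mathcal W^0$ by a regular section of $\mathcal W^1$. Thus $\cO_L=\Sym(\RHom(\cA,\cB)^\vee)$ in the derived sense. Moreover $L$ is reduced and Du Bois. If $\cA$ is a family of bundles, then $L$ has rational singularities, and it is irreducible if $B$ is.
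\end{prop}

\begin{proof}
Both kinds of singularities are preserved by products and smooth maps. After twisting, it therefore suffices to treat the scheme $H$ of triples $(x,y,\phi)$ with $\phi_{h(a)}x_a=y_a\phi_{t(a)}$. Here $x$ and $y$ are representations of dimensions $e$ and $e+m\delta$, and $x$ has no preinjective summand. Let $d$ be the expected dimension of $H$.

Consider a point of $H$ over $\C[z]/z^k$. For $1\le l\le k$, the reduction modulo $z$ of $\ker(\phi\bmod z^l)$ is a submodule of $x\bmod z$. Let $u^l$ be its dimension vector. These vectors record the elementary divisors of the $\phi_i$. Prescribing them imposes $\sum_{l,i}u^l_i(u^l_i+m\delta_i)$ conditions on $\phi$; see \cite{Doc13}. With $\phi$ in Smith normal form, one reads off that the linear equations on $(x,y)$ have corank $\sum_{l,a}u^l_{t(a)}(u^l_{h(a)}+m\delta_{h(a)})$. So this stratum of the jet scheme has dimension at most
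\[kd-\sum_l\big(\langle u^l,u^l\rangle+m\langle u^l,\delta\rangle\big).\]
Submodules of $x\bmod z$ have no preinjective summands, so every term of the sum is nonnegative.

For $k=1$ we see that $H$ is a complete intersection. By \cite{Mus02}, its log canonical threshold equals its codimension. This forces $H$ to be generically reduced, hence reduced, and then it is Du Bois by \cite{Sch07}.

If $x\bmod z$ is preprojective, no nonzero $u^l$ lies in $\mathbb Z\delta$. Then only the irreducible stratum with all $u^l=0$ has dimension $kd$, while every component has dimension at least $kd$. So the jet schemes of this open part of $H$ are irreducible, and it has rational singularities by \cite{Mus01}. In this case $L$ is normal with connected fibers over $B$, which gives the last assertion.
\end{proof}

\begin{lem}\label{lem:theta}
If $U$ is semisimple regular, then $\{\Omega_U\}=\Theta_U$.
\end{lem}

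\begin{proof}
Use Section \ref{ss:pres} with $v=\dim U$. The subsheaves $K\subset F_0$ with quotient $U$ are parametrized by $B=\prod_j\operatorname{Gr}(r_j,\Hom(F_0,S_j))$. By (A) and Proposition \ref{prop:hom}, the scheme of maps $F_1\to K$ is irreducible, has rational singularities, and is cut out of $W\times B$ by a regular section of $\Hom(F_1,F_0/K)$.

Over $W^\circ$ it is the pull-back of the scheme of modules $N\in V$ equipped with $r_j$-dimensional subspaces of $\Hom(N,S_j)$. So the latter has the same properties in $V\times B$. It is birational to $\Omega_U$, since the resulting map $N\to U$ is an isomorphism on a nonempty open set. Applying \eqref{eq:gysin} to its Koszul class gives $\Theta_U$.
\end{proof}

Let $h_m$ be the class $1$ in dimension $m\delta$. Let $\sum g_mz^m$ be the inverse of $\sum h_mz^m$ with respect to $\star$.

\begin{lem}\label{lem:xi}
For $m\ge1$ we have $g_m=(-1)^m\xi^{m-1}$.
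\end{lem}

\begin{proof}
Let $v=m\delta$. As $x$ ranges over $\PP^1$, the determinant of $\RHom(N,\cO_x)$ is a binary form of degree $m$ whose coefficients are semi-invariants of weight $\xi$. For regular $N$ its divisor is the support of $N$. This gives a map $V\to\C^{m+1}$.

Let $m=c_1+\dots+c_k$ with all $c_l>0$. Multiplication of forms maps the Segre cone over $\prod\PP^{c_l}$ to $\C^{m+1}$. This map is finite, and it is flat because the cone is Cohen--Macaulay. Its base change $Y\to V$ is therefore Cohen--Macaulay. The variety $Z$ of flags with subquotients of dimensions $c_l\delta$ maps properly to $Y$.

We claim that $Z\to Y$ is an isomorphism outside codimension two on both sides. Modules with preinjective part of dimension $e\ne0$ have codimension at least $\langle e,e\rangle-m\langle e,\delta\rangle\ge2$. On regular modules the support map to $\PP^m$ is equidimensional, since each fiber consists of finitely many orbits, all of codimension at least $m$. The same statements hold for each subquotient. So outside codimension two, in $V$ and in $Z$, the support of $N$ is reduced except for at most one double point, which is an ordinary point where $N$ is cyclic. For such $N$, flags are the same as factorizations of the support divisor. This proves the claim.

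Thus $Y$ is normal and $\omega_Z$ pushes forward to $\omega_Y$. By Kempf's criterion $Y$ has rational singularities, so
\[h_{c_1}\star\dots\star h_{c_k}=[\cO_Y]=(1-\xi)^{m+1}\sum_{j\ge0}\xi^j\prod_l\binom{c_l+j}{j}.\]
Sum over compositions with sign $(-1)^k$, and use $\sum_c\binom{c+j}jz^c=(1-z)^{-j-1}$. The result is $g_m=(-1)^m(1-\xi)^{m+1}\sum_j\binom{j+1}m\xi^j=(-1)^m\xi^{m-1}$.
\end{proof}

\section{Gluing on symmetric powers}\label{s:glue}

Fix $n\ge0$. Let $\XX^{(n)}=[\XX^n/\mathfrak S_n]$, and let $\pi\colon\XX^{(n)}\to\PP^n$ be its coarse space. The functor $\pi_*$ is exact. A sheaf $N$ on $\XX$ gives a sheaf $N^{\bn}$ on $\XX^{(n)}$, and
\[\RHom(N^{\bn},N'^{\bn})=\Gamma^n\RHom(N,N'),\]
where $\Gamma^n$ denotes symmetric tensors. In families, tensor powers are derived. For a projective variety $B$ and a bundle $\cA$ on $B\times\XX^{(n)}$, write
\[\textstyle\int_B\cA=R\Gamma(B,\cA^*)^\vee\in D^b(\XX^{(n)}).\]

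\subsection{Descent}
Let $R\Gamma_h(Y)$ denote the cohomology of the Du Bois complex $\underline\Omega^0_Y$. It is the cohomology of $\cO$ in the $h$-topology \cite{HJ14}, so it is functorial at the level of complexes. It equals $R\Gamma(Y,\cO)$ when $Y$ is Du Bois, in particular when $Y$ has rational singularities \cite{Kov99}. Call a proper variety $Y$ \emph{acyclic} if $R\Gamma_h(Y)=\C$.

\begin{lem}\label{lem:descent}
Let $g\colon Y\to X$ be proper.
\begin{enumerate}
\item[(a)] If $Rg_*\cO_Y=\cO_X$, then the fibers of $g$ are acyclic.
\item[(b)] If $X'\subset X$ is closed and the fibers over $X\setminus X'$ are acyclic, then $R\Gamma_h(X,X')\cong R\Gamma_h(Y,g^{-1}X')$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The fibers are connected. The surjection $H^i(Y_x,\C)\to H^i_h(Y_x)$ factors through the analytic stalk of $R^ig_*\cO_Y$, which vanishes for $i>0$.

(b) Let $j$ be the inclusion of $X\setminus X'$. By \cite{Sai00}, the cone of the map is the cohomology of $\operatorname{Gr}_F^0\operatorname{DR}$ of the complex of mixed Hodge modules $j_!\operatorname{Cone}(\mathbb Q\to g_*\mathbb Q)$. Stratifying, we write this complex as an iterated extension of shifts of extensions by zero of admissible variations. By hypothesis these variations have $\operatorname{Gr}_F^p=0$ for $p\le0$. On a normal crossing compactification of a stratum over $X$, every term of $\operatorname{Gr}_F^0$ of the logarithmic de Rham complex therefore vanishes. Since $\operatorname{Gr}_F\operatorname{DR}$ commutes with proper push-forward, the cone is zero.
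\end{proof}

\subsection{Chains of modifications}
Let $F$ be a rigid bundle, let $K\ne0$ be a rigid subbundle, and put $P=F/K$. For a set $\beta=\{b_0<\dots<b_p\}$ of nonnegative integers, let $B_\beta$ be the variety of chains
\[K_{b_0}\subset\dots\subset K_{b_p}\subset F,\qquad[K_b]=[K]+b\delta,\qquad F/K_{b_p}\in\overline{P_{b_p}}.\]
If $P=0$, only $\beta=\{0\}$ occurs. In general only finitely many $B_\beta$ are nonempty. By (A) and Corollary \ref{cor:rat}, these are irreducible and have rational singularities.

For $b<b'$, the bundle $P_b$ degenerates to $P_{b'}\oplus H_{b'-b}$. So omitting members of a chain makes $B_\bullet$ a semi-simplicial variety. Let $\cG$ be the total complex of the objects $\int_{B_\beta}K_{b_0}^{\bn}[p]$. It has an augmentation $\cG\to F^{\bn}$.

\begin{prop}\label{prop:glue}
There is a quotient sheaf $\cV$ of $F^{*\bn}$ such that the augmentation factors as $\cG\to\cV^\vee\to F^{\bn}$, and such that the cone $\mathcal C$ of $\cG\to\cV^\vee$ satisfies $\pi_*(K^{*\bn}\otimes\mathcal C)=0$.
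\end{prop}

\begin{proof}
\emph{Step 1: the sheaf $\cV$.} Let $Z$ be the variety of subsheaves $S\subset F^*$ with $S\in\overline{P^*}$. Let $\cQ=F^*/S$, and put $\cV=R\Gamma(Z,\cQ^{\bn})$. Apply Proposition \ref{prop:tower} after twisting. For all large $k$, it shows that $\RHom_{\XX^n}(T(-k)^{\bn},\cV)$ lies in degree zero and is a quotient of $\Hom_{\XX^n}(T(-k)^{\bn},F^{*\bn})$. So $\cV$ is a quotient sheaf of $F^{*\bn}$.

Each $K_b\in B_{\{b\}}$ is annihilated by some $S\in Z$. Indeed, this is a closed condition, and it holds generically because $P^*\subset P_b^*$. Hence the kernel of $F^{*\bn}\to\cV$ maps to zero in every $K_b^{*\bn}$. Now $\cG^\vee$ lies in degrees $\ge0$, and its $\mathcal H^0$ embeds in $\bigoplus_b\Gamma(B_{\{b\}},K_b^{*\bn})$. We obtain a map $\cV\to\cG^\vee$, whose dual is the required factorization.

\emph{Step 2: reduction.} Fix a large $k$. Let $L$ be the scheme of pairs $(S,f)$ with $S\in Z$ and $f\colon K(-k)\to F$ annihilated by $S$. It is the scheme of maps $\cQ\to K^*(k)$. By (A) and Proposition \ref{prop:hom}, it is Du Bois, and
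\[R\Gamma(L,\cO)_n=\RHom(\cV,K^*(k)^{\bn})^*.\]
The right side lies in degrees $\le0$, and its $H^0$ is a quotient of $\Sym^n\Hom(K(-k),F)^*$. This holds for all $n$. So the derived direct image of $\cO_L$ in $\Hom(K(-k),F)$ is the structure sheaf of the image of $L$. By Lemma \ref{lem:descent}(a), the nonempty fibers of this projection are acyclic.

Let $Y_\beta$ be the total space of the bundle $\Hom(K(-k),K_{b_0})$ on $B_\beta$. Then $R\Gamma(Y_\bullet,\cO)_n=\RHom(K(-k)^{\bn},\cG)^*$. We will show that
\begin{equation}\label{eq:compare}
R\Gamma_h(Y_\bullet)\cong R\Gamma_h(L),
\end{equation}
compatibly with the maps from functions on $\Hom(K(-k),F)$. Both sides are then the same quotient of that polynomial ring. So $\RHom(K(-k)^{\bn},\mathcal C)=0$ for all large $k$, which implies the proposition.

Let $\tilde Y_\beta\subset Y_\beta\times Z$ be the locus where $S$ annihilates the chain, and put $\tilde Y_\emptyset=L$. A fiber of $\tilde Y_\beta\to Y_\beta$ is the fiber of $L$ over any injective map $K(-k)\to K_{b_0}\subset F$. It is nonempty by Step 1, hence acyclic. So $R\Gamma_h(Y_\bullet)\cong R\Gamma_h(\tilde Y_\bullet)$, and it remains to compare $\tilde Y_\bullet$ with $L$.

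\emph{Step 3: torsion sheaves.} Let $u$ be the class of a torsion sheaf. A general sheaf of class $u+m\delta$ is the sum of $H_m$ and a general sheaf of class $u$. Hence every sheaf of class $u+m\delta$ has a subsheaf of class $m\delta$.

Suppose that $u-\delta$ is not the class of a torsion sheaf. Then sheaves of class $u$ are supported at the orbifold points, so this subsheaf is generically unique. By (A), forgetting it is a proper birational map of smooth stacks. Thus, for every sheaf of class $u+m\delta$, the variety of its quotients of class $u$ is acyclic.

\emph{Step 4: the fibers over $L$.} Let $S\in Z$, with saturation $\tilde S\subset F^*$ and annihilator $\tilde K\subset F$. We claim that every $K'\subset\tilde K$ of class $[K]+b\delta$, with $b\ge0$, lies in $B_{\{b\}}$.

The class of $\tilde S/S$ is $b\delta$ plus the class of $\mathcal Ext^1(\tilde K/K',\cO)$. So Step 3 gives $S\subset S'\subset\tilde S$ with $[S'/S]=b\delta$. The general extension of this kind is $P_b^*$, so $S'\in\overline{P_b^*}$. For every bundle $N$ we get
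\[\dim\Hom(F/K',N)=\dim\Hom(N^*,\tilde S)\ge\dim\Hom(N^*,S')\ge\dim\Hom(P_b,N).\]
After twisting, the inequality between the outer terms also holds for regular and preinjective $N$, since then $\Ext^1(P_b,N)=0$. The claim follows from (B).

Write $[\tilde K]-[K]=u+c\delta$, where $u$ is the class of a torsion sheaf and $c\ge0$ is maximal. Stratify $L$ so that $c$ is constant on strata. Over a stratum, $\tilde Y_\beta$ is empty if $\beta$ has an element larger than $c$. Suppose instead that all elements of $\beta$ are smaller than $c$. We check that the fibers of $\tilde Y_{\beta\cup\{c\}}\to\tilde Y_\beta$ are acyclic.

For $\beta\ne\emptyset$, a fiber is the variety of quotients of class $u$ of $\tilde K/K_{b_p}$, and Step 3 applies. For $\beta=\emptyset$, it is the variety of quotients of class $u$ of $\tilde K$ that kill $f$. This depends only on a bounded jet of $f$ at the orbifold points. As $k$ is large, we may replace $f$ by an injective map with the same jet, and Step 3 applies again.

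By Lemma \ref{lem:descent}(b), the terms of the augmented complex cancel in pairs over each stratum. This proves \eqref{eq:compare}.
\end{proof}

\subsection{Local conditions}
Let $\iota\colon J\to K$ be an injection of bundles with torsion cokernel $R$. For bundles $\cA,\cB$ on $\XX^{(n)}$, let $\Phi(\cA,\cB)$ be the image of the map
\[\pi_*(\cA\otimes J^{\bn})\otimes\pi_*(K^{*\bn}\otimes\cB)\to\pi_*(\cA\otimes\cB)\]
induced by $\iota$. Exact sequences of bundles split locally over $\PP^n$, so $\Phi$ is exact in each variable. Applying it termwise to finite resolutions by bundles, we extend it to $D^b(\XX^{(n)})$.

For a bundle $K'$ locally isomorphic to $K$, let $\Fl_R(K')$ be the variety of flags $K'=K^0\supset\dots\supset K^r=J'$ whose subquotients are the layers of $R$. It is a tower of products of Grassmann bundles.

\begin{prop}\label{prop:local}
\begin{enumerate}
\item[(a)] The inclusions $J'\subset K'$ induce an isomorphism
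\[\pi_*\Big(\cA\otimes\int_{\Fl_R(K')}J'^{\bn}\Big)\cong\Phi(\cA,K'^{\bn}),\]
also when $K'$ varies in a family.
\item[(b)] For $\cA,\cB\in D^b(\XX^{(n)})$, we have $\Phi(\cA,\cB)=0$ if $\pi_*(\cA\otimes J^{\bn})=0$ or $\pi_*(K^{*\bn}\otimes\cB)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Both assertions are local on $\PP^n$, and locally a family of bundles is constant. The completion of $\XX^{(n)}$ over a divisor is a product over the points of its support, and the constructions respect this product.

So we work on $[\operatorname{Spec}\C[z]/\mu_p]$ with $R$ supported at the origin. Sheaves are then representations of the cyclic quiver, and bundles are sums of $p$ kinds of line bundles. The map $\iota$ may be taken diagonal, with powers of $z$ as entries. Thus everything is graded by the degree in $z$.

Let $L$ be a bundle that contains $J\oplus K$ and at least $n$ line bundles of each kind as summands. Every bundle on the symmetric power is locally a summand of a sum of copies of $L^{\bn}$. For any bundle $L'$, the space $\Phi(L^{*\bn},L'^{\bn})\subset\Gamma^n\Hom(L,L')$ is spanned by the $f^{\otimes n}$ with $f$ factoring through $\iota$.

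(a) We may take $K'=K$ and $\cA=L^{*\bn}$. Choose $k$ with $z^kK\subset J'$ for all $J'$. The bundle $\eta=\Hom(L,J'/z^kK)$ on $\Fl_R(K)$ maps properly to $\Hom(L,K/z^kK)$. For a general flag we have $K/J'\cong R$, and the flag is the radical filtration. So $\eta$ maps birationally onto the closure $X_k$ of the set of truncations of maps that factor through $\iota$.

Modulo $z^k$, the module $L$ is projective and $K$ is injective. Hence $X_k$ is also the closure of the set of all maps factoring through $U=J/z^kK$. Moreover, the pairs of maps $L\to U'\to K/z^kK$ form a vector bundle over the variety of degenerations $U'$ of $U$. By \cite{LP90}, the invariants of the base change group of $U$ on this bundle are generated by the entries of the composite map and by traces of cycles. The traces vanish, so $X_k$ is the invariant-theoretic quotient. By (C) and \cite{Bou87}, it has rational singularities.

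Consequently $\int\Gamma^j\eta$ is the span of the $j$th powers of points of $X_k$, for every $j$. Since $\Hom(L,J')=\eta\oplus\Hom(L,z^kK)$, the complex $\int\Gamma^n\Hom(L,J')$ is a graded subspace of $\Gamma^n\Hom(L,K)$. It agrees with $\Phi(L^{*\bn},K^{\bn})$ in degrees less than $k$. Now let $k\to\infty$.

(b) The two cases are exchanged by dualizing $\iota$, so we treat the first. By Nakayama's lemma we may replace $\cA$ by its derived restriction over a point of $\PP^n$. The functor $\pi_*(-\otimes J^{\bn})$ is exact, so we may then assume that $\cA$ is a simple sheaf. It is an outer product over the points of the divisor, and the hypothesis holds for one factor. This puts us in the local setting above, and we may take $\cB=L^{\bn}$.

We may also assume $p\ge2$. For $p=1$, pull back along $[\operatorname{Spec}\C[z^{1/2}]/\mu_2]\to\operatorname{Spec}\C[z]$, which changes neither $\Phi$ nor the hypothesis, and pass to composition factors again.

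Simple sheaves at the origin are irreducible representations of $\mu_p\wr\mathfrak S_n$, indexed by $p$-tuples of partitions $(\lambda^j)$. If a bundle $J'$ has $s_j(J')$ summands of kind $j$, then
\[\pi_*(\cA\otimes J'^{\bn})=\bigotimes_j\mathbb S_{\lambda^j}\C^{s_j(J')}.\]
So there is a $j$ such that $\lambda^j$ has more than $s_j(J)$ rows. Write $L=K\oplus N$. Since $p\ge2$, there is a full-rank subsheaf $N_k\subset z^kN$ with no summand of kind $j$. Let $\Phi_k$ be defined by the inclusion $J\oplus N_k\to L$.

Apply (a) to $\Phi_k$. Every $J'$ that occurs has $s_j(J')=s_j(J)$, so $\Phi_k(\cA,L^{\bn})=0$. Modulo $z^k$, the new inclusion is $\iota\oplus0$. Hence $\Phi_k$ and $\Phi$ agree in degrees less than $k$ on a graded resolution of $\cA$. Letting $k\to\infty$ gives $\Phi(\cA,L^{\bn})=0$.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

Part (a) follows from Corollary \ref{cor:rat} and Lemmas \ref{lem:layers} and \ref{lem:IR}. For part (b) we may assume $V\ne0$.

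Regard the presentation $F_1\to F_0$ of $M$ as a map of sheaves. Its kernel is $I[-1]$ and its cokernel is $P\oplus R$. Let $J$ be its image and put $K=\ker(F_0\to P)$, so that $K/J=R$. The bundles $J$ and $K$ are the kernels of the module surjections from $F_0$ to $P\oplus R$ and to $P$. So they are projective, hence rigid.

Apply Proposition \ref{prop:glue} to $K\subset F_0$, obtaining $B_\beta$, $\cG$ and $\cV$. Apply it also to $J^*\subset F_1^*$, whose quotient is $I'$, obtaining $B'_\alpha$, $\cG'$ and $\cV'$. We write the chains in $B'_\alpha$ as $J_{a_0}^*\subset\dots\subset J_{a_q}^*$. With $\Phi$ defined by $J\subset K$, consider
\[C_n=R\Gamma\big(\PP^n,\Phi(\cG',\cG)\big)\longrightarrow\Gamma^nW.\]

\subsection*{First description}
Propositions \ref{prop:glue} and \ref{prop:local}(b) give $\Phi(\cG',\cG)\cong\Phi(\cV'^\vee,\cV^\vee)$. Resolve $\cV'$ and $\cV$ by bundles, starting with $F_1^{\bn}$ and $F_0^{*\bn}$. This represents $\Phi(\cG',\cG)$ by a complex of sheaves in degrees $\ge0$ whose degree zero term is a subsheaf of $\pi_*(F_1^{*\bn}\otimes F_0^{\bn})$. Therefore $C_n^*$ lies in degrees $\le0$, and $\Sym^nW^*$ surjects onto $H^0(C_n^*)$.

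\subsection*{Second description}
Let $L_{\alpha,\beta}$ parametrize a chain in $B'_\alpha$, a chain in $B_\beta$, a flag in $\Fl_R(K_{b_0})$ ending in $J'$, and a map $J_{a_0}\to J'$. The composite
\[F_1\to J_{a_0}\to J'\subset F_0\]
determines that map, so it defines a proper morphism $L_{\alpha,\beta}\to W$. We have $[J']-[J_{a_0}]=(a_0+b_0)\delta$. By (A), Corollary \ref{cor:rat} and Proposition \ref{prop:hom}, each nonempty $L_{\alpha,\beta}$ is irreducible with rational singularities.

By Propositions \ref{prop:hom} and \ref{prop:local}(a), $C_n^*$ is the total complex of the objects $R\Gamma(L_{\alpha,\beta},\cO)_n[-p-q]$. So it lies in degrees $\ge0$, and its $H^0$ embeds in $\bigoplus_{a,b}H^0(L_{\{a\},\{b\}},\cO)_n$.

The two descriptions together show that $\bigoplus_nC_n^*$ is the coordinate ring of the reduced union $X\subset W$ of the images of the $L_{\alpha,\beta}$. Everything is $G$-equivariant. Graded characters determine classes in $K_{G\times\C^*}(W)$, so
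\begin{equation}\label{eq:euler}
[\cO_X]=\sum_{\alpha,\beta}(-1)^{p+q}\,[R\Gamma(L_{\alpha,\beta},\cO)]\quad\text{in }K_G(W).
\end{equation}

\subsection*{Restriction to $W^\circ$}
Let $L_{\alpha,\beta}$ be nonempty, and put $a=a_q$ and $b=b_p$. The sheaf $P_b$ is a quotient of $F_0$, so $\Ext^1(T,P_b)=0$ and $b$ is admissible. A general point of $L_{\alpha,\beta}$ gives a map $F_1\to F_0$ that kills a copy of $(I'_a)^*$. If $a$ is not admissible, this bundle receives a nonzero map from $T$, and so the image of $L_{\alpha,\beta}$ misses $W^\circ$.

Conversely, let $a$ and $b$ be admissible. Take a presentation of
\[N=P_b\oplus R\oplus H_{a+b}\oplus I_a,\]
together with an ordered partition of the $a+b$ summands of $H_{a+b}$ into sets of sizes
\begin{equation}\label{eq:sizes}
b_p-b_{p-1},\ \dots,\ b_1-b_0,\ a_0+b_0,\ a_1-a_0,\ \dots,\ a_q-a_{q-1}.
\end{equation}
The preimages in $F_0$ of the corresponding partial sums define a point of $L_{\alpha,\beta}$. We obtain in this way exactly the points at which the cones of all the successive maps are general, since all extensions between these cones split. Such points are dense. Each $N$ is a degeneration of $M$, with $N=M$ for $a=b=0$. So $X\cap W^\circ$ is the preimage of $\Omega_M$.

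Let $c_1,\dots,c_k$ be the list \eqref{eq:sizes}. The same data describe a general flag of submodules with subquotients $P_b,R,H_{c_1},\dots,H_{c_k},I_a$. By birational invariance, the term of \eqref{eq:euler} indexed by $(\alpha,\beta)$ restricts to the pull-back of
\[(-1)^{p+q}\,\{\Omega_{P_b}\}\star\{\Omega_R\}\star h_{c_1}\star\dots\star h_{c_k}\star\{\Omega_{I_a}\}.\]

\subsection*{Summation}
Fix $a$ and $b$, and put $m=a+b$. The signed sum of the middle factors over all $\alpha,\beta$ with these maxima is
\[\sum_{i\le a,\ j\le b}g_j\star h_{m-i-j}\star g_i.\]
The sum over all $i+j\le m$ is $g_m$. Terms with $i>a$ exist only if $b\ge1$, and then they also sum to $g_m$. The same holds with the roles exchanged, and no term has both $i>a$ and $j>b$. So the displayed sum is $1$ if $a=b=0$, is $0$ if exactly one of $a,b$ vanishes, and is $-g_m$ otherwise. By Section \ref{ss:pres},
\[[\cO_{\Omega_M}]=\{\Omega_P\}\star\{\Omega_R\}\star\{\Omega_I\}-\sum_{a,b\ge1}\{\Omega_{P_b}\}\star\{\Omega_R\}\star g_{a+b}\star\{\Omega_{I_a}\}.\]
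Lemmas \ref{lem:layers}, \ref{lem:IR}, \ref{lem:theta} and \ref{lem:xi} turn this into \eqref{eq:main}.\qed

\section{Consequences}\label{s:cons}

\begin{cor}
Every orbit closure of an acyclic Euclidean quiver is Du Bois, and in particular seminormal.
\end{cor}

\begin{proof}
We use Kov\'acs' criterion \cite{Kov99}: a variety $Y$ is Du Bois if $\cO_Y\to\underline\Omega^0_Y$ has a left inverse. Let $\bar L_{\alpha,\beta}$ be the image of $L_{\alpha,\beta}$ in $B'_\alpha\times B_\beta\times W$. By Proposition \ref{prop:local}(a), the derived direct image of $\cO_{L_{\alpha,\beta}}$ there is dual in degree $n$ to $R\Gamma(\PP^n,\Phi(J_{a_0}^{*\bn},K_{b_0}^{\bn}))$. Fiberwise, this complex lies in degrees $\ge0$ and its $H^0$ embeds in $\Gamma^nW$. So the direct image is $\cO_{\bar L_{\alpha,\beta}}$, and $\bar L_{\alpha,\beta}$ is Du Bois by the criterion.

By functoriality of $\Phi$, the $\bar L_{\alpha,\beta}$ form a bi-semi-simplicial variety over the affine variety $X$. Its cohomology is $\bigoplus_nC_n^*=\C[X]$. Pull-back to it therefore gives a left inverse of $\cO_X\to\underline\Omega^0_X$. Hence $X$ is Du Bois, and so is $\Omega_M$.
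\end{proof}

\begin{remark}
By \eqref{eq:main}, the class depends only on $P$, on $I$, and on the dimension vectors and multiplicities of the simple summands of each layer of $R$. It does not depend on the positions of the points in the support of $R$. If $P$ has no quotient $H_1$, or $I$ has no submodule $H_1$, it is the single residue $\IR(P,R,I)$.
\end{remark}

\begin{remark}
For wild quivers we treat only preprojective and preinjective modules. A formula for all modules would need finer data than dimension vectors and homomorphisms between summands. For example, compare five distinct lines in $\C^2$ with five lines of which exactly two coincide. Both configurations have endomorphism ring $\C$, but a $2\times2$ minor vanishes on only one of the orbit closures, so their classes differ. For configurations of lines, Berget and Fink \cite{BF19} show that the matroid determines the class.
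\end{remark}

\end{document}
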